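\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\GL{\mathit{GL}}
\def\SL{\mathit{SL}}
\def\PSL{\mathit{PSL}}
\def\Aff{\mathit{Aff}}
\def\diag{\mathrm{diag}}
\def\Area{\mathrm{Area}}

\title{Periodic Polygonal Billiards: Recurrence and Bigons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study billiards in the complement of a doubly periodic array of polygons, by way of abelian covers of half-translation surfaces. We characterize the surfaces all of whose abelian covers are recurrent in almost every direction. We deduce that the billiard flow is recurrent for a dense $G_\delta$ set of periodic arrays of polygons with disjoint convex hulls. Going beyond a theorem of Avila and Hubert, we also prove recurrence in almost every direction for every right-angled array with finite horizon, and for the wind-tree model over every lattice. The latter answers a question of Fr\k{a}czek and Hubert.
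\end{abstract}
\maketitle

\section{Introduction}

A basic question about a billiard among doubly periodic obstacles in the plane is whether almost every trajectory comes back. For dispersing obstacles with finite horizon it does, by results of Conze \cite{Co} and Schmidt \cite{Sc} which rest on the central limit theorem. For polygonal obstacles this route is closed, since trajectories can spread faster than a random walk \cite{DHL}. Gutkin \cite{Gu} and Conze and Gutkin \cite{CG} proved that a topologically typical $\Z$-periodic polygonal billiard is recurrent, and left the $\Z^2$-periodic case open. Progress on that case has concerned special tables. For the wind-tree model, which has one rectangle at each point of $\Z^2$, recurrence in almost every direction was proved for some rectangles in \cite{HLT} and for all rectangles by Avila and Hubert \cite{AH}. In \cite{Pa} the rectangle is replaced by a symmetric right-angled polygon, and in \cite{Fr} a rational table is made recurrent by adding suitable obstacles to it. Fr\k{a}czek and Hubert \cite{FH} treated rectangles placed along a lattice $(1,\lambda)\Z+(0,1)\Z$. They noted that recurrence holds for almost every lattice and rectangle, and asked whether it holds for all of them. These results on $\Z^2$-periodic tables are all obtained by finding cylinders which lift to cylinders in an infinite cover.

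We follow instead an idea of Hooper and Weiss \cite{HW}. They showed that a single affine automorphism with non-trivial derivative which acts trivially on holonomy-free homology controls the Veech groups of all recurrent $\Z$-covers at once, and they detected such automorphisms among multi-twists by computing intersection numbers. A typical table has no useful affine automorphisms, but it turns out to be enough that a twist move one straight segment without changing its homology class. The segment and its image form what we call a \emph{bigon} (Proposition \ref{prop:twist}). One bigon is necessary and sufficient for all abelian covers of a half-translation surface, of any rank, to be recurrent in almost every direction (Theorem \ref{thm:criterion}). We apply this to \emph{even} tables, meaning rational tables whose reflection group contains $-I$. For any obstacle shapes of this kind, recurrence in almost every direction holds for all periodic placements with disjoint convex hulls, apart from a locally finite union of proper affine subspaces (Theorem \ref{thm:placements}). This yields our main result: among doubly periodic polygonal tables whose obstacles have prescribed numbers of vertices and disjoint convex hulls, the recurrent ones form a dense $G_\delta$ (Theorem \ref{thm:generic}). For right-angled tables we prove recurrence in almost every direction unless every side of every obstacle borders an infinite corridor (Theorem \ref{thm:right}). In the last section we answer the question of Fr\k{a}czek and Hubert (Section \ref{sect:FH}), and find recurrent covers which contain no cylinder at all (Section \ref{sect:nocyl}).

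We do not treat rational tables which are not even, nor the exceptional right-angled tables with more than one obstacle per period. We also do not know whether the dense $G_\delta$ has full measure.

\section{Abelian covers of half-translation surfaces}

Throughout, $S$ is a closed connected half-translation surface. Thus $S$ has a flat metric with a finite set $\Sigma$ of cone points, and an atlas on $S\smallsetminus\Sigma$ with transition maps $z\mapsto \pm z+c$. We assume that the linear holonomy is non-trivial. The orientation double cover $M\to S$ is then a connected translation surface, whose deck involution $\sigma$ has derivative $-I$.

\begin{definition}[Abelian covers]
Given a homomorphism $\varphi:H_1(S;\Z)\to\Z^n$, we write $\widetilde S_\varphi$ for the $\Z^n$-cover of $S$ with monodromy $\varphi$, and $\widetilde M_\varphi$ for its pullback to $M$.
\end{definition}

We write $F^\theta_t$ and $\widetilde F^\theta_t$ for the straight-line flows in direction $\theta$ on $M$ and on $\widetilde M_\varphi$. A measure preserving flow is \emph{recurrent} if almost every point of any measurable set returns to that set at arbitrarily large times.

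Each coordinate of $\varphi$ pulls back to intersection with a $\sigma$-invariant class in $H_1(M;\Z)$. Since $\sigma$ negates holonomy vectors, this class has zero holonomy. So when $n=1$ the flow $\widetilde F^\theta_t$ is recurrent for a.e.\ $\theta$, by \cite{HW}. That argument is special to $n=1$.

The group $\GL^+(2,\R)$ acts on the stratum $\mathcal Q$ containing $S$. Let $g_t=\diag(e^t,e^{-t})$, and let $r_\theta$ be the rotation taking direction $\theta$ to the upward vertical. We will use the following known results.

\begin{theorem}\label{thm:known}~
\begin{enumerate}
\item \cite{KMS} The flow $F^\theta_t$ is ergodic for a.e.\ $\theta$.
\item \cite[Theorem 1.1]{CE} Let $U\subset\mathcal Q$ be an open set which meets the $\SL(2,\R)$-orbit of $S$. For a.e.\ $\theta$ there are $t_j\to\infty$ with $g_{t_j}r_\theta S\in U$.
\item \cite[Theorem 2.2]{EMM} A closed $\GL^+(2,\R)$-invariant subset of $\mathcal Q$ is a finite union of affine invariant submanifolds. In particular, near any point it is a finite union of linear subspaces in period coordinates.
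\end{enumerate}
\end{theorem}

Statement (2) is a weak form of the equidistribution of $g_tr_\theta S$ in the orbit closure. Statements (2) and (3) are formulated in the sources for translation surfaces, and as usual they are applied to $S$ through its orientation double cover.

\section{Bigons}

A \emph{segment} is a straight path of positive finite length in $S\smallsetminus\Sigma$. Its direction is defined up to sign.

\begin{definition}[Bigons]
A \emph{bigon} in $S$ is a pair $(\alpha,\beta)$ of non-parallel segments with the same initial point and the same terminal point, such that the loop $\alpha\beta^{-1}$ is zero in $H_1(S;\Z)$.
\end{definition}

The two sides may cross each other, and they need not bound a disk. Having a bigon is a $\GL^+(2,\R)$-invariant property, and an element of $\SL(2,\R)$ makes $\alpha$ vertical and $\beta$ horizontal.

\begin{lemma}[Stability]\label{lem:stable}
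Suppose $S_0$ has a bigon $(\alpha,\beta)$ with $\alpha$ vertical and $\beta$ horizontal. Then there are a neighborhood $U$ of $S_0$ and constants $a>0$, $L>1$ with the following property. For each $S'\in U$, the double cover $M'$ contains an open set $A'$ of area at least $a$, such that the upward orbit of each $x\in A'$ begins with a lift of the vertical side of a bigon. The other side of this bigon is horizontal, and both sides have length in $[1/L,L]$.
\end{lemma}

\begin{proof}
Lift $\alpha$ to an upward orbit segment in $M_0$, starting at $x_0$. Prolong $\alpha$ and $\beta$ slightly past their terminal point, so that they cross transversally there. By deforming a triangulation, we identify each nearby $S'$ with $S_0$ through a piecewise affine homeomorphism whose derivative is close to the identity. If $S'$ is near $S_0$ and $x$ is near $x_0$, then the vertical and horizontal segments of $S'$ which start at the image of $x$, and have the same lengths and senses as the prolonged segments, are uniformly close to them. Hence they avoid the cone points, and they cross near the terminal point of $\alpha$. Stop them at this crossing. The resulting loop is uniformly close to $\alpha\beta^{-1}$, so it is homotopic to it. We may therefore take for $A'$ a small fixed disk about $x_0$.
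\end{proof}

\begin{corollary}\label{cor:closed}
The surfaces in $\mathcal Q$ without a bigon form a finite union of affine invariant submanifolds.
\end{corollary}

\begin{proof}
This set is invariant, and it is closed by Lemma \ref{lem:stable}. Apply Theorem \ref{thm:known}(3).
\end{proof}

In the next proof we pull back short returns by the Teichm\"uller flow. This device comes from the cylinder criterion of \cite{AH}, which was combined with \cite{CE} in \cite{FH}.

\begin{theorem}[Recurrence criterion]\label{thm:criterion}
The following are equivalent.
\begin{enumerate}
\item $S$ has a bigon.
\item For a.e.\ $\theta$, the flow $\widetilde F^\theta_t$ on $\widetilde M_\varphi$ is recurrent for every $\varphi$.
\item When $\varphi$ is an isomorphism, $\widetilde F^\theta_t$ is recurrent for some direction $\theta$ in which $M$ has no closed orbit.
\end{enumerate}
\end{theorem}

\begin{proof}
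Assume (1). Some $S_0$ in the $\SL(2,\R)$-orbit of $S$ satisfies the hypothesis of Lemma \ref{lem:stable}, which provides $U$, $a$ and $L$. By Theorem \ref{thm:known}, for a.e.\ $\theta$ the flow $F^\theta_t$ is ergodic and there are $t_j\to\infty$ with $g_{t_j}r_\theta S\in U$. Fix such a $\theta$, and any $\varphi$.

Let $A_j\subset M$ correspond to the set $A'\subset g_{t_j}r_\theta M$, so that $\Area(A_j)\ge a$. If $x\in A_j$, there is a time $T\ge e^{t_j}/L$ such that the image in $S$ of the orbit from $x$ to $F^\theta_Tx$ is closed up to a null-homologous loop by a segment of length at most $Le^{-t_j}$. This loop lifts to a loop in $\widetilde S_\varphi$. So for any lift $\widetilde x\in\widetilde M_\varphi$ of $x$, the images of $\widetilde x$ and $\widetilde F^\theta_T\widetilde x$ in $\widetilde S_\varphi$ are within distance $Le^{-t_j}$.

Let $Y\subset M$ be the set of points whose lifts have an infinite forward orbit which visits some compact set at arbitrarily large times. This set is measurable and invariant. The map $\widetilde M_\varphi\to\widetilde S_\varphi$ is proper, so up to a null set $Y$ contains every point which lies in infinitely many $A_j$. Thus $\Area(Y)\ge a$, and by ergodicity $Y$ has full measure.

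Suppose $W$ is a wandering set for the time one map $\widetilde F^\theta_1$. For any compact $K$,
$$\sum_{n\ge0}\Area\big(W\cap \widetilde F^\theta_{-n}K\big)=\sum_{n\ge0}\Area\big(\widetilde F^\theta_nW\cap K\big)\le\Area(K)<\infty.$$
So a.e.\ point of $W$ visits each compact set at only finitely many positive integer times. The flow has unit speed, so such a point does not lie over $Y$. Hence $W$ is null. Therefore $\widetilde F^\theta_1$ is conservative, which gives (2).

Statement (2) implies (3), because only countably many directions contain closed orbits.

Assume (3). Take a small open square in $\widetilde M_\varphi$, away from the preimage of $\Sigma$, with two sides in direction $\theta$. The orbit of a.e.\ point $\widetilde x$ of the square avoids the preimage of $\Sigma$, leaves the square and returns to it. It then meets the transversal through $\widetilde x$ at a point $\widetilde y$, and $\widetilde y\ne\widetilde x$ because no orbit is closed. The orbit segment and the transversal segment from $\widetilde x$ to $\widetilde y$ project to a loop in $S$ whose class lies in $\ker\varphi=\{0\}$. They form a bigon.
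\end{proof}

\section{Twists}

The Dehn twist in a curve $\gamma$ acts on relative homology by $x\mapsto x+i(x,\gamma)\gamma$. This formula is the basis of the lifting criterion for multi-twists in \cite{HW}. On a half-translation surface a segment can cross the core of a cylinder twice with opposite signs, and then the twist fixes its class. We now give a condition under which the twisted path can be straightened to a segment.

By a \emph{cylinder} we mean a closed Euclidean cylinder embedded in $S\smallsetminus\Sigma$. It need not be maximal. If it is not vertical, let $c$ be the absolute value of the horizontal component of the holonomy of its core, and let $h$ be the length of a vertical segment crossing it.

\begin{proposition}[Twisting a segment]\label{prop:twist}
Let $C$ be a non-vertical cylinder. Suppose a vertical segment $\alpha_0$ of length $\ell$ begins by leaving $C$ through one boundary component, and ends by arriving at the same component from outside $C$. Suppose that $\alpha_0$ can be slid along this component, through horizontal distance $w$ to either side, without meeting $\Sigma$. If
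$$c\,\ell<w\,h,$$
then $S$ has a bigon.
\end{proposition}

\begin{proof}
A shear $(x,y)\mapsto(x,y+\mu x)$ makes $C$ horizontal and changes none of $c,h,\ell,w$. So we may write $C=(\R/c\Z)\times[-h,0]$, where $\alpha_0$ leaves $(a,0)$ going up and arrives at $(b,0)$ going down. For $|u|\le w$, the vertical segments of length $\ell$ leaving $(a+u,0)$ sweep out an immersed rectangle $R$ which avoids $\Sigma$. In the coordinates of $C$, parallel transport along $\alpha_0$ is $-I$. So the segment with offset $u$ arrives at $(b-u,0)$.

Prolong $\alpha_0$ to a vertical segment $\alpha$ from $(a,-h/2)$ to $(b,-h/2)$. Put
$$s=\frac{2c}{h+\ell},\qquad u_0=\frac{s\ell}{2}.$$
Then $u_0<w$ and $sh/2+u_0=c$. Let $\beta$ start at $(a,-h/2)$ in direction $(s,1)$. It reaches the top of $C$ at abscissa $a+c-u_0$, so it enters $R$ with offset $-u_0$. It crosses $R$ and leaves it with offset $u_0$. It then enters $C$ at $(b-u_0,0)$ in direction $(-s,-1)$, and reaches $(b-c,-h/2)$. This is the terminal point of $\alpha$, and we stop $\beta$ there.

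Let $\gamma$ be the core curve $y=-h/2$, oriented to the right. By the description just given, $\beta$ is homotopic rel endpoints to the path which runs once around $\gamma$, follows $\alpha$, and then runs once around $\gamma$ backward. So $\beta\alpha^{-1}$ has homology class $\gamma-\gamma=0$.
\end{proof}

\section{Periodic tables}

A \emph{table} consists of a lattice $\Lambda\subset\R^2$ and $k\geq 1$ closed polygonal disks $O_1,\dots,O_k$, such that the \emph{obstacles} $O_i+\lambda$, for $1\le i\le k$ and $\lambda\in\Lambda$, are pairwise disjoint. The billiard takes place in the complement $E$ of their interiors. The quotient $Q=E/\Lambda$ is a torus with $k$ holes. For each side $e$ let $\rho_e\in O(2)$ be the linear part of the reflection in $e$, and let $D$ be the group generated by the $\rho_e$.

\begin{definition}[Even tables]
A table, or a finite collection of polygons, is \emph{even} if $D$ is finite and contains $-I$. Equivalently, the angles between the sides are rational multiples of $\pi$ with even least common denominator.
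\end{definition}

We unfold an even table as in \cite{ZK}. Let $M$ be the quotient of $Q\times D$ in which $(x,d)$ is identified with $(x,d\rho_e)$ for $x\in e$. The charts $(x,d)\mapsto dx$ make $M$ a connected translation surface. We call $Q\times\{d\}$ \emph{sheet} $d$. In its chart, it is the torus $\R^2/d\Lambda$ with the interiors of the $dO_i$ removed. The involution $\sigma(x,d)=(x,-d)$ is given in these charts by $z\mapsto -z$. The \emph{surface of the table} is the half-translation surface $S=M/\sigma$, and $M$ is its orientation double cover.

The projection $M\to Q\subset\R^2/\Lambda$ factors through $S$, so it induces a homomorphism $\varphi:H_1(S;\Z)\to\Lambda\cong\Z^2$. This is where evenness is used. The cover $\widetilde M_\varphi$ is the unfolding of $E$. If no reflection in $D$ fixes $\theta$, then $(x,d)\mapsto(x,d^{-1}\theta)$ identifies $\widetilde F^\theta_t$ with the billiard flow on the invariant set $E\times D\theta$. When this flow is recurrent, we say that the table is \emph{recurrent in direction $\theta$}. Theorem \ref{thm:criterion} gives the following.

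\begin{corollary}\label{cor:table}
If the surface of an even table has a bigon, then the table is recurrent in almost every direction.
\end{corollary}

A table is \emph{right-angled} if all its sides are horizontal or vertical. Such a table is even, and $S$ is the double of $Q$ along its boundary. A \emph{corridor} is an open infinite strip which misses all obstacles. A side \emph{borders} a corridor if it lies in the boundary of the corridor.

\begin{theorem}[Right-angled tables]\label{thm:right}
If some side of a right-angled table does not border a corridor, then the table is recurrent in almost every direction.
\end{theorem}

\begin{proof}
Let $e$ be such a side. By symmetry we may assume that $e$ lies on the line $y=0$, with its obstacle above it. Call an obstacle \emph{blocking} if its projection to the $y$-axis contains an interval $(-\varepsilon,0)$.

We claim that there are blocking obstacles arbitrarily far to the left and to the right. If $\Lambda$ has no non-zero horizontal vector, then both horizontal rays from $e$ are dense in $\R^2/\Lambda$. Each meets the interiors of infinitely many obstacles, and the claim follows. Otherwise, up to horizontal translations in $\Lambda$, only finitely many obstacles meet the strip $-1\le y\le0$. If none were blocking, some strip $-\varepsilon<y<0$ would be a corridor bordered by $e$. So one is blocking, and so are its horizontal translates.

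Choose a box $[-N,N]\times[-1,0]$ whose horizontal range covers $e$, a blocking obstacle to its left and a blocking obstacle to its right. Choose $h<1/2$ so small that no obstacle meeting the box has a vertex with height in $(-2h,0)$. The obstacles then meet $[-N,N]\times(-2h,0)$ in rectangles of full height. So the gap directly beneath $e$ is a rectangle $[x_1,x_2]\times(-2h,0)\subset E$ whose vertical sides lie in $\partial E$, and $e\subset[x_1,x_2]\times\{0\}$.

For $0<\eta<h$, the double of $[x_1,x_2]\times[-\eta-h,-\eta]$ is a horizontal cylinder $C\subset S$, with height $h$ and circumference $c=2(x_2-x_1)$. Let $\alpha_0$ go up from the top of $C$ to the midpoint of $e$ in one copy of $Q$, and back down to the top of $C$ in the other. It has length $\ell=2\eta$, and it can be slid through $w=|e|/4$. For small $\eta$ we have $c\ell<wh$. Now apply Proposition \ref{prop:twist} and Corollary \ref{cor:table}.
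\end{proof}

\begin{corollary}
A right-angled table is recurrent in almost every direction in each of the following cases.
\begin{enumerate}
\item It has finite horizon, that is, free flights have bounded length.
\item $\Lambda$ has no non-zero horizontal vector, or no non-zero vertical vector.
\item Some obstacle is not a rectangle.
\end{enumerate}
\end{corollary}

\begin{proof}
In cases (1) and (2), corridors are absent in at least one of the two coordinate directions. In case (3), $E$ has a corner of angle $\pi/2$, and neither side at that corner borders a corridor.
\end{proof}

\section{Typical tables}

A general even table has no visible cylinder to twist in. However, by Corollary \ref{cor:closed} it suffices to find a bigon for one table in a connected linear family. Linear families of unfoldings were used to study orbit closures in \cite{MW}. We will look among very sparse tables, where the lattices of different sheets behave independently. The same independence underlies the Boltzmann--Grad limit computed in \cite{LM}.

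\begin{lemma}[Independence of the sheets]\label{lem:lattices}
Let $D\subset O(2)$ be a finite group in which the elements preserving the vertical axis are exactly $\pm I$. For $d\in D$ let $L_d=L_{-d}$ be a unimodular lattice. Then there are unimodular lattices $\Lambda_t$ such that $g_td\Lambda_t\to L_d$ as $t\to\infty$, for every $d\in D$.
\end{lemma}

\begin{proof}
Let $d$ range over representatives of $D/\{\pm I\}$. Put $j_d=\diag(\det d,1)$ and $h_d(t)=j_dg_td\in\SL(2,\R)$. For distinct representatives $d,d'$, the upper right entry of $d'd^{-1}$ is non-zero, and that of $h_{d'}(t)h_d(t)^{-1}$ is $\pm e^{2t}$ times as large. So $h_{d'}(t)h_d(t)^{-1}\to\infty$.

By a theorem of Mozes \cite{Mo}, the action of $\SL(2,\R)$ on the space of unimodular lattices is mixing of all orders. Hence for any non-empty open sets $U_d$, the measure of $\bigcap_d h_d(t)^{-1}U_d$ tends to the product of the measures of the $U_d$. In particular the intersection is non-empty for all large $t$. Now let $U_d$ run through a neighborhood basis of $j_dL_d$.
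\end{proof}

\begin{proposition}[Sparse tables]\label{prop:sparse}
Let $O$ be the union of an even collection of disjoint polygons. There is a lattice $\Lambda$ such that the $\Lambda$-translates of the convex hull of $O$ are pairwise disjoint, and the surface of the resulting table has a bigon.
\end{proposition}

\begin{proof}
We may apply a similarity to $O$. So assume that $O$ lies in the open unit disk $B$, and let $M_0$ be the unfolding of the table formed by $O$ and a square lattice of side $3$. Rotating this table rotates $M_0$ and conjugates $D$, and all but countably many directions on $M_0$ are minimal \cite{ZK}. So after a rotation, the vertical flow on $M_0$ is minimal and $D$ satisfies the hypothesis of Lemma \ref{lem:lattices}. In particular no side is vertical in any sheet.

\medskip
\emph{Step 1: passages.} Unfold the billiard in the complement of the single copy $O$, so that sheet $d$ is the plane with the interior of $dO$ removed. For $d\ne d'$, a \emph{passage from $d$ to $d'$} is an upward vertical segment in this unfolding which avoids the vertices, starts on the line $y=-1$ in sheet $d$, and ends on the line $y=1$ in sheet $d'$.

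A dense forward orbit in $M_0$ which avoids the vertices visits the exterior of $B$ in every sheet infinitely often. It changes sheets only while it lies over $B$, and a visit to $B$ which changes the sheet extends to a passage. So any two sheets are joined by a chain of passages. Choose a chain through sheets
$$d_0,\ d_1,\ \dots,\ d_m=-d_0$$
with $m$ as small as possible, over all choices of $d_0$. By minimality, $d_0,\dots,d_{m-1}$ are distinct in $D/\{\pm I\}$.

The $i$-th passage runs from a point $(a_i,-1)$ in sheet $d_{i-1}$ to a point $(b_i,1)$ in sheet $d_i$, where $|a_i|,|b_i|<1$. Choose $w\in(0,1/2)$ so that each of these passages can be slid horizontally by any $u$ with $|u|\le2w$ without meeting a vertex. The slid passage has the same length and runs from $(a_i+u,-1)$ to $(b_i+u,1)$. In every sheet it stays in the rectangle $K=[-2,2]\times[-1,1]$.

\medskip
\emph{Step 2: the lattice.} Fix $\eta>0$ with
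\begin{equation}\label{eq:eta}
50(m+1)\eta<w.
\end{equation}
Define unimodular lattices by
$$L_{\pm d_i}=\Z\,(1/\eta,0)+\Z\,(b_i-a_{i+1},\eta)\qquad\text{for }0<i<m,$$
and by $L_d=\Z\,(5,0)+\Z\,(0,1/5)$ for all other $d$, including $\pm d_0$. Let $\Lambda_t$ be given by Lemma \ref{lem:lattices}. We show that $\Lambda=e^t\Lambda_t$ works for large $t$.

Put $G_t=\diag(1,e^{-2t})$ and $K_t=G_tK$. Then $G_td\Lambda=g_td\Lambda_t\to L_d$, while $K_t$ shrinks to $[-2,2]\times\{0\}$. No $L_d$ has a non-zero vector in $[-4,4]\times\{0\}$. So for large $t$ and every $d$, the translates of $K_t$ by $G_td\Lambda$ are pairwise disjoint. Taking $d=I$, we see that the $\Lambda$-translates of the convex hull of $O$ are disjoint.

Let $M$ and $S$ be the surfaces of this table. Sheet $d$ of $G_tM$ is the torus $\R^2/G_td\Lambda$ with holes inside the embedded rectangle $K_t$. The images under $G_t$ of our passages, and of their slid copies, are vertical segments in $G_tM$. Their lengths tend to zero as $t\to\infty$.

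\medskip
\emph{Step 3: the twist.} The lattice $G_td_0\Lambda$ contains a vector $v_t\to(5,0)$. Consider the closed strip bounded by the lines parallel to $v_t$ through $(0,-\eta)$ and $(0,-\eta-1/10)$. Since $\eta<1/10$, for large $t$ it projects to a cylinder $C$ in sheet $d_0$ which misses $K_t$. As $C$ lies inside one sheet, it embeds in $G_tS$. It has $c=5+o(1)$ and $h=1/10$.

Start on the top boundary of the strip at abscissa $a_1+u$, where $|u|\le w$, and move upward in $G_tM$. After distance $\eta+o(1)$ we reach $K_t$ and follow a slid copy of the first passage. Suppose we have just completed a copy of the $i$-th passage, with $i<m$, at abscissa $b_i+u+o(1)$ in sheet $d_i$. After distance $\eta+o(1)$ we meet the next translate of $K_t$, namely its translate by the lattice vector close to $(b_i-a_{i+1},\eta)$. Our abscissa relative to that translate is $a_{i+1}+u+o(1)$. So for large $t$ we follow a copy of passage $i+1$, slid by less than $2w$.

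After the last passage we leave $K_t$ going up in sheet $-d_0$. Since $\sigma$ is $z\mapsto-z$ in charts, after a further distance $\eta+o(1)$ we arrive, from outside $\sigma C$, at the image under $\sigma$ of the top boundary of $C$. All the error terms are uniform in $u$.

In $G_tS$ we have obtained a vertical segment from the top of $C$ to the top of $C$. It has length $\ell=(m+1)\eta+o(1)$, and it can be slid through $w$. By \eqref{eq:eta}, $c\ell<wh$ for large $t$. By Proposition \ref{prop:twist}, $G_tS$ has a bigon, and hence so does $S$.
\end{proof}

A \emph{placement} of polygons $O_1,\dots,O_k$ is a tuple $(v,p)=(v_1,v_2,p_1,\dots,p_k)\in\R^{2k+4}$ such that $v_1,v_2$ is a positively oriented basis of a lattice $\Lambda$, and the convex hulls of the polygons $O_i+p_i+\lambda$, $\lambda\in\Lambda$, are pairwise disjoint. The placements form an open set, and each defines a table. For convex polygons, the condition on convex hulls is no restriction.

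\begin{theorem}\label{thm:placements}
Let $O_1,\dots,O_k$ be an even collection of polygons. There is a closed subset $Z$ of the space of placements, which is locally a finite union of proper affine subspaces, such that every placement outside $Z$ gives a table which is recurrent in almost every direction. In particular, this holds for an open dense set of placements of full measure.
\end{theorem}

\begin{proof}
Translate each $O_i$ so that it contains the origin. Let $\mathcal P\subset\R^{2k+5}$ be the open set of triples $(s,v,p)$ for which $s>0$ and $(v,p)$ is a placement of $sO_1,\dots,sO_k$.

We first check that $\mathcal P$ is connected. The set of $(v,p)$ for which the $p_i$ are distinct modulo $\Lambda$ is path connected. Indeed, it is homeomorphic to the product of $\GL^+(2,\R)$ with the complement in $\R^{2k}$ of a locally finite union of affine subspaces of codimension two. Any compact path in this set gives a path in $\mathcal P$ once $s$ is small enough. Since decreasing $s$ never leaves $\mathcal P$, connectedness follows.

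The surfaces of the tables in $\mathcal P$ lie in one stratum and vary continuously. Each period of $M$ is a sum of vectors $d(z-z')$, where $d\in D$ and $z,z'$ are vertices of obstacles. These vertices are linear functions of $(s,v,p)$, so the period coordinates are locally linear functions on $\mathcal P$.

Let $Z'\subset\mathcal P$ be the set of parameters whose surface has no bigon. By Corollary \ref{cor:closed}, $Z'$ is closed and is locally a finite union of linear subspaces. At a limit of interior points of $Z'$, one of these subspaces must be all of $\R^{2k+5}$. So the interior of $Z'$ is both open and closed in $\mathcal P$. Applying Proposition \ref{prop:sparse} to translates of the $O_i$ with disjoint convex hulls, we see that $Z'\ne\mathcal P$. Hence $Z'$ has empty interior.

Let $Z=Z'\cap\{s=1\}$. It is locally a finite union of affine subspaces. These are proper, because $Z'$ is invariant under scaling and has empty interior. Outside $Z$, Corollary \ref{cor:table} applies.
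\end{proof}

We now drop all assumptions on the angles. Fix $n_1,\dots,n_k\ge3$. Let $\mathcal T$ be the space of tables in which $O_i$ has exactly $n_i$ vertices and the obstacles have pairwise disjoint convex hulls. Recording the vertices and a basis of $\Lambda$ makes $\mathcal T$ an open subset of a Euclidean space. We pass from rational to typical tables by a Baire category argument, in the manner of \cite{ZK,KMS}.

\begin{theorem}[Typical tables are recurrent]\label{thm:generic}
The tables whose billiard flow on $E\times S^1$ is recurrent with respect to Liouville measure form a dense $G_\delta$ subset of $\mathcal T$.
\end{theorem}

\begin{proof}
Parametrize the outgoing unit vectors based on the sides of $O_1,\dots,O_k$ by the side, the relative position along it, and the angle. This identifies them with a finite union $\Omega$ of rectangles $(0,1)\times(0,\pi)$, which does not depend on the table. The measure induced on $\Omega$ by Liouville measure is finite, and it is equivalent to the normalized Lebesgue measure $\nu$.

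For $\tau\in\mathcal T$, let $R(\tau)\subset\Omega$ be the set of vectors whose trajectory hits $O_1\cup\dots\cup O_k$ again before meeting any vertex. Here we mean these $k$ obstacles, not their translates. If the flow is recurrent, then $\nu(R(\tau))=1$. Conversely, suppose $\nu(R(\tau))=1$. Then the first return map to $\Omega$ is defined almost everywhere and preserves a finite measure, so it is recurrent by Poincar\'e's theorem. The same holds for each translate of $\Omega$. Almost every trajectory meets an obstacle, since almost every ray is dense in $\R^2/\Lambda$. So the flow is recurrent.

A finite trajectory which avoids the vertices meets the sides transversally, so it persists under small changes of the table and of the initial vector. Thus $\{(\tau,x):x\in R(\tau)\}$ is open. By Fatou's lemma, $\tau\mapsto\nu(R(\tau))$ is lower semicontinuous. The set of recurrent tables is therefore the $G_\delta$ set
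$$\bigcap_{j\ge1}\big\{\tau\in\mathcal T:\ \nu(R(\tau))>1-1/j\big\}.$$

It remains to prove density. Given a table, perturb the lines containing the sides of the $O_i$ so that their directions are dyadic rational multiples of $\pi$. The rotations in $D$ then form a finite cyclic $2$-group. It is non-trivial, since there are non-parallel sides, so it contains $-I$. By Theorem \ref{thm:placements}, an arbitrarily small change of placement now gives a table $\tau$ which is recurrent in almost every direction. By Fubini's theorem, $\nu(R(\tau))=1$.
\end{proof}

\section{Examples}

\subsection{A question of Fr\k{a}czek and Hubert}\label{sect:FH}
Let $E(\Lambda,a,b)$ be the right-angled table with one $a\times b$ rectangle at each point of $\Lambda$. Theorem 1.3 of \cite{FH} states that it is recurrent in almost every direction when $\Lambda=(1,\lambda)\Z+(0,1)\Z$ and $0<a,b<1$. Its authors expressed the hope that this holds for all parameters, and pointed to a classification of orbit closures as a step toward a proof. No such classification is needed.

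\begin{proposition}
Every table $E(\Lambda,a,b)$ is recurrent in almost every direction.
\end{proposition}

\begin{proof}
If there is no vertical corridor, Theorem \ref{thm:right} applies. If there is one, then $\Lambda$ has a primitive vertical vector $(0,q)$, its projection to the $x$-axis is a discrete group $p\Z$, and $a<p$. Also $b<q$, since the rectangles are disjoint. The map $\diag(1/p,1/q)$ takes billiard trajectories to billiard trajectories and preserves null sets of directions. It carries the table to one covered by the theorem of \cite{FH} just quoted.
\end{proof}

\subsection{Tables with a sharp corner}
A single corner can force recurrence for all values of the other parameters, with no condition on convex hulls.

\begin{proposition}
Suppose $D$ is finite and $E$ has a corner of angle $\pi/(2m)$ for some integer $m\ge1$. Then the table is recurrent in almost every direction.
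\end{proposition}

\begin{proof}
The two reflections at the corner generate a group of order $4m$ which contains $-I$. So the table is even. The corner unfolds to points of $M$ of angle $2\pi$ which are fixed by $\sigma$, and near the image of such a point $S$ is a disk modulo $z\mapsto-z$. For small $\varepsilon$, the segments from $(\varepsilon,-\varepsilon)$ to $(\varepsilon,\varepsilon)$ and to $(-\varepsilon,-\varepsilon)$ have the same endpoints in $S$. They lie in a topological disk, so they form a bigon.
\end{proof}

\subsection{Square tiled tables}
For tables with integer vertices, the twists in the proof of Theorem \ref{thm:right} can be made global, and the argument of \cite{HW} applies directly. The use of curves with zero algebraic intersection goes back to \cite{Th}.

\begin{proposition}
Suppose a right-angled table has all its vertices in $\Z^2$ and has no horizontal or vertical corridor. Then the Veech group of the unfolding of $E$ has limit set $\R\mathbb{P}^1$.
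\end{proposition}

\begin{proof}
The surface $S$ is tiled by squares, so the derivatives of its orientation preserving affine automorphisms form a lattice in $\PSL(2,\R)$ \cite{GJ}. Among these automorphisms are a horizontal multi-twist $f$ and a vertical multi-twist $g$. Since there are no corridors in these directions, each core curve is the double of a segment joining two sides. The involution exchanging the two copies of $Q$ negates the classes of these curves, and it reverses the orientation of $S$. So any two core curves have algebraic intersection zero, and $f$ and $g$ commute on $H_1(S;\Z)$.

The derivatives of $f$ and $g$ do not commute in $\PSL(2,\R)$. Hence the derivatives of the automorphisms acting trivially on $H_1(S;\Z)$ form a non-trivial normal subgroup of a lattice. Such a subgroup has full limit set, and these automorphisms lift to $\widetilde M_\varphi$.
\end{proof}

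\subsection{Recurrent covers without cylinders}\label{sect:nocyl}
Finally, we show that bigons are strictly more general than the cylinders used in \cite{AH,FH}.

\begin{proposition}
In each component of each stratum $\mathcal Q$, the conditions of Theorem \ref{thm:criterion} hold outside a finite union of proper affine invariant submanifolds. If $S$ has only one cone point and $\varphi$ is an isomorphism, then $\widetilde M_\varphi$ contains no cylinder.
\end{proposition}

\begin{proof}
Each component contains a surface obtained by gluing together boundary segments of a single horizontal cylinder \cite{Zo}. Since the linear holonomy is non-trivial, two segments on the same boundary component are glued to each other. Trim a collar of height $\eta$ from both ends of the cylinder. Proposition \ref{prop:twist} applies to the trimmed cylinder with $\ell=2\eta$, once $\eta$ is small. The first statement now follows from Corollary \ref{cor:closed}.

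A cylinder in $\widetilde M_\varphi$ would give a simple closed geodesic in $S\smallsetminus\Sigma$ which is null-homologous, and hence separating. Each of its two sides has odd Euler characteristic, so each contains a cone point by the Gauss--Bonnet formula. This is impossible if $S$ has only one cone point.
\end{proof}

\end{document}
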